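\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarksnumbered=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{assumption}[definition]{Assumption}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

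\title{Absence of localization for disordered $3d$ Weyl semimetals with internode scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three-dimensional lattice Weyl fermions in a Gaussian on-site random potential, with a smooth ultraviolet cutoff around the Weyl nodes. No hierarchical approximation is made, and the potential scatters between the nodes. Under a condition that holds for generic magnetic Weyl semimetals, we prove dynamical delocalization at every energy, including the nodal one, and at every disorder strength. The fractional moments of the Green's function decay at most algebraically, and the transport exponent is at least $1/3$. The proof is nonperturbative. It rests on an exact sum rule, which expresses the chiral anomaly of the disordered ensemble, and on a geometric formula showing that localized states cannot satisfy it.
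\end{abstract}

\section{Introduction}

Disordered quantum systems in three dimensions are expected to have a localized and a delocalized phase \cite{A}. Localization at strong disorder has been understood mathematically since \cite{FS,AM}. On the other side of the transition, the recent preprint \cite{OAI} obtains an interval of absolutely continuous spectrum for the weakly disordered Anderson model on $\Z^d$, $d\geq 3$. The starting point there is a metal with an extended Fermi surface and a long mean free path.

Weyl semimetals pose a different problem. Their Fermi surface consists of finitely many points, the Weyl nodes, where two energy bands meet conically. Weak disorder is perturbatively irrelevant at a node \cite{Fr}. It has been argued that rare fluctuations of the potential nevertheless create states at the nodal energy \cite{NHS,PHD}; see \cite{BDA} for the opposite view and \cite{Wi} for recent work. The density of states, however, does not decide whether the system is an insulator. At the node the conductance on the scale of the mean free path is expected to be of order one, however weak the disorder \cite{Bu}, so there is no large conductance to expand around. Field-theoretic arguments predict that a magnetic Weyl semimetal still cannot localize, even when its nodes are coupled \cite{AB,YB,Bu}.

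Rigorous results are few. Antinucci, Fresta and Porta \cite{AFP} constructed a hierarchical version of the supersymmetric field theory of one node at weak disorder. They proved algebraic decay of the two-point function, which corresponds to the averaged Green's function. As they point out, this is compatible with delocalization, but it concerns neither the modulus of the Green's function nor internode scattering. Weak quasiperiodic potentials are treated in \cite{Ma}. Topological methods give at least one delocalized energy in two-dimensional Hall systems \cite{BES,GKS,PRR}. They also exclude localization for boundary states of topological insulators, such as an isolated Weyl cone \cite{PSB}.

For coupled nodes, the topological approach meets three difficulties:
\begin{itemize}
\item[(i)] the total chirality vanishes, and an arbitrarily weak periodic potential connecting two opposite nodes can open a gap;
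\item[(ii)] the clean Hall conductivity is not quantized, but disorder could in principle renormalize it to a quantized value (see the discussion in \cite{YB});
\item[(iii)] there is no spectral gap, so states cross the Fermi level whenever a parameter is varied.
\end{itemize}

In this paper we overcome these difficulties for the non-hierarchical theory with a smooth ultraviolet cutoff. We keep the Gaussian on-site disorder of \cite{AFP} and all the scattering processes between the nodes. We prove that, at every energy and every disorder strength, the Green's function at distance $\eta$ from the real axis extends over lengths of order at least $\eta^{-1/3}$, in the sense of high moments. To our knowledge, this is the first proof of delocalization at a Weyl node in the presence of random internode scattering.

The argument is as follows. Let $U$ be a unitary function of the Hamiltonian that differs from the identity only in an energy window of width $\eta$. Move the nodes relative to each other by an amount $s$. Up to a gauge transformation, this does not change the law of $U$. As a consequence, a certain trilinear expression in the derivatives of $U$ keeps the nonzero value it has in the clean system. Now regard $|U(x,y)|^2$ as a flow on the lattice. If the flow nearly splits into bounded cells, the trilinear expression is close to the $s$-derivative of the mean oriented area enclosed by the flow. But this area does not depend on $s$, so the flow cannot split. Finally, the states in the window have density $O(\eta)$. If they were much smaller than $\eta^{-1/3}$, they would be isolated, and the flow would split.

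Several ingredients have precedents. A statistical $U(1)$ symmetry of the internode mass is the basis of the heuristic vortex argument of \cite{YB,Bu}. The trilinear expression is the odd Chern number of \cite{PSB}, with one spatial derivative replaced by the motion of the nodes. The oriented area plays the role of the orbital magnetization of localized states in \cite{EGS}. Our counting estimate adapts an argument of \cite{CGK}.

Section \ref{sec:model} defines the model and states the main result, Theorem \ref{thm:main}. In Section \ref{sec:anomaly} we prove the sum rule and show that the flow cannot split. Section \ref{sec:proof} completes the proof. Appendix \ref{app:tech} contains the technical lemmas, and Appendix \ref{app:sym} establishes the symmetry of the ensemble.

\section{The model}\label{sec:model}

\subsection{The clean system}

We work on $\ell^2(\Z^3;\C^2)$, with position operators $X_j$ and Brillouin zone $\T^3=\R^3/2\pi\Z^3$. Translation invariant operators are identified with their symbols. We set $|x|=\max_j|x_j|$. The matrix-valued kernel of an operator $A$ is $A(x,y)$, and $|A(x,y)|$ is its Hilbert--Schmidt norm.

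The Bloch Hamiltonian is
\begin{equation}
h(k)=d_0(k)+d(k)\cdot\sigma\;,\qquad d_0\in C^\infty(\T^3;\R)\;,\quad d\in C^\infty(\T^3;\R^3)\;,
\end{equation}
where $\sigma$ is the vector of Pauli matrices. The Weyl nodes are the zeros of $d$. We fix cutoff functions $\chi_1,\ldots,\chi_N\in C^\infty(\T^3;[0,1])$ and call $B_a=\{\chi_a>0\}$ the \emph{valleys}. We require that the valleys have disjoint closures and that $|d_0|<\|d\|$ on each $\partial B_a$. The case of interest is that $\chi_a=1$ in a neighborhood of the $a$-th node. The \emph{charge} of a valley is the Brouwer degree
\begin{equation}
\nu_a:=\deg(d,B_a,0)\;.
\end{equation}
For a valley containing one conical node, this is its chirality $\pm1$.

Let $\chi=\sum_a\chi_a$, let $\Pi_a$ be the projection onto momenta in $B_a$, and let $\Pi=\sum_a\Pi_a$. The clean Hamiltonian with cutoff is the self-adjoint operator $H_0:=h/\chi$ on $\Ran\Pi$. For $z\notin\R$ its resolvent, extended by zero, is
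\begin{equation}\label{eq:cov}
(H_0-z)^{-1}\Pi=\chi\,(h-z\chi)^{-1}\;.
\end{equation}
This is a smooth function on $\T^3$. It equals the lattice resolvent $(h-z)^{-1}$ where $\chi=1$, and it vanishes outside the valleys. We write $R:=(H_0-i)^{-1}\Pi$.

\begin{assumption}\label{ass}
There are real numbers $q_1,\ldots,q_N$ such that $\kappa:=\sum_a q_a\nu_a\neq0$ and
\begin{equation}\label{eq:sep}
(\overline{B_a}-\overline{B_b})\cap(\overline{B_c}-\overline{B_d})=\emptyset\qquad\text{whenever }q_a-q_b\neq q_c-q_d\;.
\end{equation}
\end{assumption}

If the valleys are small enough neighborhoods of conical nodes $k^{(a)}$, the assumption holds in each of the following cases.
\begin{itemize}
\item[(a)] There is one valley, as in \cite{AFP}. Take $q_1=1$.
\item[(b)] There are two valleys and $2(k^{(1)}-k^{(2)})\neq0$ in $\T^3$. Take $q=(1,0)$.
\item[(c)] There is any number of valleys, and $\sum_a\nu_ak^{(a)}$ has infinite order in the group $\T^3$. Take $q_a=\gamma(k^{(a)})$, where $\gamma:\T^3\to\R$ is an additive map that does not vanish on this element. Such a map exists because $\R$ is divisible.
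\end{itemize}
The vector in (c) determines the clean anomalous Hall conductivity, up to a quantized part. The standard example of (b) is $d_0=0$ and
\begin{equation}
d(k)=(\sin k_1,\ \sin k_2,\ 2-\cos k_1-\cos k_2+\cos k_3-\cos K)\;,
\end{equation}
with $0<K<\pi$, $K\neq\pi/2$. Here one may also take the valleys to be the slabs $|k_3\mp K|<r$ with $r$ small, so that only one momentum component is cut off.

\subsection{The disordered Hamiltonian}

Let $V$ be multiplication by i.i.d.\ standard real Gaussian variables $(V_x)_{x\in\Z^3}$. For $\lambda\in\R$ we define
\begin{equation}\label{eq:H}
H:=H_0+\lambda\,\Pi V\Pi\qquad\text{on }\Ran\Pi\;.
\end{equation}
The internode terms $\Pi_aV\Pi_b$ are all present, with the same coupling as the intranode terms. Let $\cS$ be the space of rapidly decreasing sequences.

\begin{lemma}\label{lem:esa}
Almost surely, for every $\lambda$, the operator $H$ is essentially self-adjoint on $R\cS$.
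\end{lemma}
\begin{proof}
See Appendix \ref{app:tech}.
\end{proof}

The Green's function is $G(z):=(H-z)^{-1}\Pi$, regarded as an operator on $\ell^2(\Z^3;\C^2)$. Functions $f(H)$ are also extended by zero. In the language of \cite{AFP}, the model is the supersymmetric field theory with the same local quartic interaction and with covariance given by (\ref{eq:cov}).

\begin{remark}
Below, $C$ and $c$ are positive constants. They may depend on the clean model, on $\lambda$, on a compact energy interval $I$ and on the exponents that appear, but not on $E\in I$ or on $\eta$. In the proofs, $\eps>0$ can be taken arbitrarily small and may change from line to line.
\end{remark}

\subsection{Main result}

For $E\in\R$, $\eta>0$ and $p\geq0$, let
\begin{equation}
\cM_p(E,\eta):=\eta\sum_{x\in\Z^3}(1+|x|)^p\,\E\,|G(x,0;E+i\eta)|^2\;.
\end{equation}
The normalization is such that $\cM_0=\E\tr\im G(0,0)$, which is $\pi$ times the smoothed density of states. In an Anderson insulator every $\cM_p$ stays bounded as $\eta\to0^+$.

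\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds. Let $\lambda>0$, $p>4$, $\eps>0$, and let $I\subset\R$ be a compact interval. Then there exist $c,\eta_0>0$ such that, for all $E\in I$ and $0<\eta<\eta_0$,
\begin{equation}\label{eq:main}
\cM_p(E,\eta)\geq c\,\eta^{-\frac{p-4}{3}+\eps}\;.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose that Assumption \ref{ass} holds, and let $\lambda>0$.
\begin{itemize}
\item[(i)] For every $E\in\R$ and $0<\vartheta<1$,
\begin{equation}
\lim_{\eta\to0^+}\ \sum_x(1+|x|)^7\,\E\,|G(x,0;E+i\eta)|^\vartheta=\infty\;.
\end{equation}
\item[(ii)] Let $f\in C_c^\infty(\R)$ be equal to $1$ on some nonempty open interval, and let $p>4$, $\eps>0$. Then, for all large $T$,
\begin{equation}\label{eq:dyn}
\frac2T\int_0^\infty dt\,e^{-2t/T}\sum_x(1+|x|)^p\,\E\,\big|\big(e^{-itH}f(H)\big)(x,0)\big|^2\geq c\,T^{\frac{p-4}{3}-\eps}\;.
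\end{equation}
\end{itemize}
\end{corollary}

\begin{remark}
By (i), the fractional moment criterion for localization \cite{AM} fails at every energy, even with superpolynomial decay in place of exponential decay. By (ii), the local transport exponent of \cite{GK} is at least $1/3$ everywhere. For comparison, the general lower bound of \cite{GK} for delocalized energies of random Schr\"odinger operators is $1/6$ in three dimensions. The value $1/3$ is the one predicted by scaling theory at a three-dimensional mobility edge \cite{We}.
\end{remark}

\noindent\underline{\it Relation with the full lattice model.} Theorem \ref{thm:main} establishes the prediction of \cite{YB,Bu} for generic magnetic Weyl semimetals with an ultraviolet cutoff. It does not cover the lattice model without cutoff. That model localizes at large $\lambda$ \cite{AM}, so a statement valid for all $\lambda$ cannot hold for it. At small $\lambda$ the modes outside the valleys are gapped, and one expects the same conclusion near the nodes. These modes, however, break the exact symmetry of Lemma \ref{lem:sym}, and we do not know how to control their effect on all scales.

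We also do not prove diffusion or absolutely continuous spectrum. Time-reversal invariant Weyl semimetals, for which the predicted protection is of $\Z_2$ type \cite{Bu}, do not satisfy Assumption \ref{ass}.

\section{The anomaly of the disordered ensemble}\label{sec:anomaly}

From now on $z=E+i\eta$, with $E\in I$ and $0<\eta\leq1$.

\subsection{Setting up the analysis}

A random operator $A$ is \emph{covariant} if translating $V$ translates its kernel. The bounded covariant operators form a finite von Neumann algebra, with trace
\begin{equation}
\tau(A):=\E\tr A(0,0)\;.
\end{equation}
We denote by $L^r$ the associated spaces, with norms $\|A\|_r=\tau((A^*A)^{r/2})^{1/r}$. We will use cyclicity of $\tau$, H\"older's inequality and its consequence, the convexity of $\log\|A\|_r$ in $1/r$; see \cite{FK}. Note that $\|A\|_2^2=\sum_x\E|A(x,0)|^2$, and that $V\in L^r$ for all $r<\infty$.

\medskip
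\noindent\underline{\it Moving the nodes.} For $|s|\leq s_0$, we translate the valley $B_a$, together with the restrictions of $h$ and $\chi$ to it, by $sq_ae_3$. Here $s_0>0$ is small and fixed. The potential $V$ is left unchanged. This defines operators $\Pi_s$, $R_s$, $H_{s,\lambda}$ and $G_{s,\lambda}$, to which Lemma \ref{lem:esa} applies. We omit the labels $s,\lambda$ when possible.

Choose $\theta_a\in C^\infty(\T^3;[0,1])$ such that, for all $|s|\leq s_0$, the function $\theta_a$ equals $1$ on the $a$-th translated valley and $0$ on the others. We resolve the Green's function into its valley components:
\begin{equation}
\bG:=(\theta_aG\theta_b)_{a,b=1}^N\qquad\text{on }\ell^2(\Z^3;\C^{2N})\;.
\end{equation}
The map $\psi\mapsto(\theta_a\psi)_a$ is isometric on $\Ran\Pi_s$. Hence $\bG$ is the resolvent of a copy of $H$, extended by zero.

\medskip
\noindent\underline{\it The energy window.} The Cayley transform $Z:=1+2i\eta\bG$ is unitary. We set
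\begin{equation}
\varrho:=\eta\im\bG=\tfrac12(1-\re Z)\;,\qquad n(x):=\tr\varrho(x,x)\;,
\end{equation}
so that $0\leq\varrho\leq1$. Fix a smooth map $u$ of the unit circle to itself, of degree one, with $u(w)=1$ for $\re w\geq0$. Define
\begin{equation}
U:=u(Z)\;.
\end{equation}
The unitary $U$ differs from $1$ only on states with energy in $[E-\eta,E+\eta]$. In particular,
\begin{equation}\label{eq:window}
\langle\psi,\varrho\psi\rangle\geq\tfrac12\|\psi\|^2\qquad\text{for all }\psi\in\Ran(U-1)\;.
\end{equation}
For $j=1,2,3$, let $\partial_j$ be the derivative with respect to $k_j$ of $e^{ik\cdot X}Ae^{-ik\cdot X}$ at $k=0$. Thus $\partial_jA=i[X_j,A]$.

\begin{lemma}[Spectral averaging]\label{lem:avg}
For $\lambda>0$, $|s|\leq s_0$ and $y\in\Z^3$,
\begin{equation}
\E\big[\tr\im G(y,y)\,\big|\,(V_x)_{x\neq y}\big]\leq\sqrt{2\pi}/\lambda\;.
\end{equation}
\end{lemma}

\begin{lemma}[A priori bounds]\label{lem:apriori}
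Let $2\leq r<\infty$.
\begin{itemize}
\item[(a)] For $A=G$ and $A=U$, the map $(k,s,\lambda)\mapsto e^{ik\cdot X}A_{s,\lambda}e^{-ik\cdot X}$ is smooth with values in $L^r$.
\item[(b)] Fix $\lambda>0$. Let $\partial^\alpha$ be a product of $|\alpha|\geq1$ derivatives among $\partial_1,\partial_2,\partial_3,\partial_s$. Then, uniformly in $|s|\leq s_0$,
\begin{equation}\label{eq:apriori}
\|U-1\|_r\leq C\eta^{1/r}\;,\qquad\|\partial^\alpha U\|_r\leq C\eta^{1/r-|\alpha|-\eps}\;.
\end{equation}
\end{itemize}
\end{lemma}

Both lemmas are proved in Appendix \ref{app:tech}. The next one, proved in Appendix \ref{app:sym}, is the only place where (\ref{eq:sep}) is used. Let $\Gamma$ be the diagonal matrix on $\C^{2N}$ that equals $q_a$ on the $a$-th copy of $\C^2$.

\begin{lemma}[Statistical axial symmetry]\label{lem:sym}
If $s_0$ is small enough, the joint law of the operators
\begin{equation}
e^{-is\Gamma X_3}\,\bG_{s,\lambda}\,e^{is\Gamma X_3}\;,\qquad\lambda\in\R\;,
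\end{equation}
does not depend on $s\in[-s_0,s_0]$.
\end{lemma}

The gauge transformation $e^{is\Gamma X_3}$ acts by a unitary matrix at each site. Therefore:
\begin{equation}\label{eq:law}
\text{the joint law of }\big(|U_s(x,y)|,\ n_s(x)\big)_{x,y\in\Z^3}\text{ does not depend on }s.
\end{equation}

\subsection{The sum rule}

Let $J_j:=U^*[X_j,U]$, and define
\begin{equation}
W:=\tau\big(U^*(\partial_sU)\,[J_1,J_2]\big)\;.
\end{equation}

\begin{proposition}\label{prp:sum}
For all $E$, $\eta$, $\lambda$ and $|s|<s_0$, one has $|W|=|\kappa|/\pi$.
\end{proposition}

\begin{proof}
For $\mu\in\{1,2,s,\lambda\}$ set $D_\mu=U^*\partial_\mu U$, and let
\[
\Omega_{\mu\nu\rho}=\tau\big(D_\mu[D_\nu,D_\rho]\big)\;.
\]
Since $D_j=iJ_j$, we have $W=-\Omega_{s12}$. By cyclicity, $\Omega$ is totally antisymmetric. It defines a closed $3$-form in the variables $(k_1,k_2,s,\lambda)$, because $dD=-D\wedge D$ and $\tau(D\wedge D\wedge D\wedge D)=0$. Lemma \ref{lem:apriori}(a) and H\"older's inequality justify these manipulations. The form does not depend on $k$, since $\tau$ is invariant under conjugation by $e^{ik\cdot X}$. Closedness therefore reads
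\begin{equation}\label{eq:closed}
\partial_\lambda\Omega_{s12}=\partial_s\Omega_{\lambda12}\;.
\end{equation}

We claim that the right-hand side vanishes. The quantity $\Omega_{\lambda12}$ is the derivative in $\lambda'$, at $\lambda'=\lambda$, of
\[
-\E\tr\big(U_{s,\lambda}^*U_{s,\lambda'}[J_1,J_2]\big)(0,0)\;.
\]
The random variable under the expectation is unchanged if both unitaries are conjugated by $e^{is\Gamma X_3}$, because this operator acts sitewise and commutes with $X_1$ and $X_2$. By Lemma \ref{lem:sym}, the expectation does not depend on $s$. This proves the claim, and so $W$ is independent of $\lambda$.

At $\lambda=0$ the unitary $U$ is translation invariant and block diagonal. Its $a$-th block is $U_a(k-sq_ae_3)$, where $U_a:\T^3\to U(2)$ equals $u\big((h-\bar z\chi)(h-z\chi)^{-1}\big)$ on $B_a$ and $1$ elsewhere. On this block $\partial_s=-q_a\partial/\partial k_3$. Hence
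\begin{equation}
|W|=\frac{1}{3(2\pi)^3}\,\Big|\sum_aq_a\int_{\T^3}\tr\,(U_a^{-1}dU_a)^{\wedge3}\Big|\;.
\end{equation}
Each integral is a homotopy invariant. Deform $u$ to the identity map, $z$ to $i$, and $d_0$ linearly to zero. The maps remain smooth, since $|d_0|<\|d\|$ on $\partial B_a$. On $B_a$ we arrive at
\[
\frac{\|d\|^2-\chi^2+2i\chi\,d\cdot\sigma}{\|d\|^2+\chi^2}\in SU(2)\;,
\]
which is the inverse stereographic projection of $d/\chi$. This map has degree $\pm\nu_a$, and the integral equals $\pm24\pi^2\nu_a$, with a sign independent of $a$. The result follows.
\end{proof}

\subsection{The oriented area}

We now fix $\lambda>0$ and show that the sum rule prevents $U$ from splitting into bounded cells.

\begin{definition}
Let $M\geq1$. An \emph{$M$-rule} is a measurable map, commuting with translations, that assigns to each array $(n(x))_{x\in\Z^3}$ a partition of $\Z^3$ into cells of diameter at most $M$. We denote by $\cC_s$ the partition assigned to $n_s$, and by $\cC_s(x)$ the cell containing $x$. The \emph{leak} of the rule is
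\begin{equation}
\Lambda:=\frac1\eta\,\E\sum_{y\notin\cC_0(0)}\Big(1+\frac{|y|}{M}\Big)^2\,|U_0(y,0)|^2\;,
\end{equation}
where $U_0$ is the value of $U$ at $s=0$.
\end{definition}

\begin{proposition}\label{prp:leak}
For every $\eps>0$ there is $c>0$ such that, for all small $\eta$ and all $M\geq1$, every $M$-rule satisfies
\begin{equation}
\Lambda\geq c\,\eta^\eps M^{-4}\;.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\Lambda\leq1$. Given a covariant partition $\cC$ with cells of diameter at most $M$, let $b(x)$ be the barycenter of $\cC(x)$, and let $\xi(x)=x-b(x)$. The components $\xi_j$ are covariant multiplication operators of norm at most $M$. With $v\wedge w=v_1w_2-v_2w_1$, define the oriented area and the unweighted leak by
\begin{align}
\cA(U,\cC)&:=\tau\big(U^*\xi_1U\xi_2-U^*\xi_2U\xi_1\big)=\E\sum_y|U(y,0)|^2\;\xi(y)\wedge\xi(0)\;,\label{eq:area}\\
\ell(U,\cC)&:=\E\sum_{y\notin\cC(0)}|U(y,0)|^2\;.
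\end{align}
By (\ref{eq:law}),
\begin{equation}\label{eq:const}
\cA(U_s,\cC_s)=\cA(U_0,\cC_0)\;,\qquad\ell(U_s,\cC_s)=\ell(U_0,\cC_0)\leq\eta\Lambda\;.
\end{equation}
We compare this with the function $F(s):=\cA(U_s,\cC_0)$, in which the partition is frozen.

\medskip
\noindent\underline{\it First derivative.} Let $\xi$ and $b$ refer to $\cC_0$. Set $D=U^*\partial_sU$, $A_j=U^*\xi_jU$ and $\widetilde J_j=A_j-\xi_j=U^*[\xi_j,U]$. We have $\partial_sA_j=[A_j,D]$ and $[A_1,A_2]=[\xi_1,\xi_2]=0$. Therefore
\begin{equation}
F'=\tau\big(D\,([\xi_2,A_1]-[\xi_1,A_2])\big)=\tau\big(D\,[\widetilde J_1,\widetilde J_2]\big)\;.
\end{equation}
At $s=0$, let $\Delta_j=J_j-\widetilde J_j=U^*[b_j,U]$. The kernel of $[b_j,U]$ vanishes inside each cell, and $|b(y)-b(0)|\leq|y|+2M$. Hence
\[
\|\Delta_j\|_2\leq2M\sqrt{\eta\Lambda}\;.
\]
By (\ref{eq:apriori}), $\|\widetilde J_j\|_r\leq2M\|U-1\|_r\leq CM\eta^{1/r}$ for $r\geq2$. It follows that $\|J_j\|_2\leq CM\eta^{1/2}$. Also $\|J_j\|_4\leq C\eta^{-1}$, again by (\ref{eq:apriori}). By interpolation, for $r>2$ close enough to $2$,
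\[
\|J_j\|_r+\|\widetilde J_j\|_r\leq CM\eta^{1/2-\eps}\;.
\]
Let $1/r+1/r'=1/2$, so that $\|D\|_{r'}\leq C\eta^{-1-\eps}$. H\"older's inequality gives
\begin{equation}\label{eq:first}
|W-F'(0)|=\big|\tau\big(D[\Delta_1,J_2]\big)+\tau\big(D[\widetilde J_1,\Delta_2]\big)\big|\leq C\eta^{-\eps}M^2\sqrt\Lambda\;.
\end{equation}

\medskip
\noindent\underline{\it Second derivative.} Since $\xi_1$ and $\xi_2$ commute, we may replace $U$ by $U-1$ in the trace in (\ref{eq:area}). By (\ref{eq:apriori}), for $|s|<s_0$,
\begin{equation}\label{eq:second}
|F''(s)|\leq CM^2\big(\|\partial_s^2U\|_2\,\|U-1\|_2+\|\partial_sU\|_2^2\big)\leq CM^2\eta^{-1-\eps}\;.
\end{equation}

\medskip
\noindent\underline{\it Change of partition.} We claim that, for any covariant unitary $U$ and any two partitions $\cC,\cC'$ as above,
\begin{equation}\label{eq:change}
|\cA(U,\cC')-\cA(U,\cC)|\leq CM^2\big(\ell(U,\cC)+\ell(U,\cC')\big)\;.
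\end{equation}
Let $v=\xi'-\xi=b-b'$ and $f(x)=v(x)\wedge\xi(x)$. If $y\in\cC(0)\cap\cC'(0)$, then $v(y)=v(0)$, and so
\[
\xi'(y)\wedge\xi'(0)-\xi(y)\wedge\xi(0)=f(0)-f(y)\;.
\]
For all other $y$, the two sides differ by at most $CM^2$. Unitarity gives $\sum_y|U(y,0)|^2=\sum_y|U(0,y)|^2=2N$. By translation invariance,
\[
\E\sum_y|U(y,0)|^2f(y)=2N\,\E f(0)=\E\sum_y|U(y,0)|^2f(0)\;.
\]
This proves (\ref{eq:change}).

Next, the triangle inequality and (\ref{eq:apriori}) give
\[
\ell(U_s,\cC_0)\leq2\ell(U_0,\cC_0)+2\|U_s-U_0\|_2^2\leq2\eta\Lambda+Cs^2\eta^{-1-\eps}\;.
\]
Apply (\ref{eq:change}) to $U_s$, $\cC_0$ and $\cC_s$, and use (\ref{eq:const}). We obtain
\begin{equation}\label{eq:third}
|F(s)-F(0)|\leq CM^2\big(\eta\Lambda+s^2\eta^{-1-\eps}\big)\;.
\end{equation}

\medskip
\noindent\underline{\it Choice of $s$.} By Proposition \ref{prp:sum}, Taylor's formula, (\ref{eq:first}), (\ref{eq:second}) and (\ref{eq:third}), for all $0<s<s_0$,
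\begin{equation}
\frac{|\kappa|}{\pi}\leq C\eta^{-\eps}M^2\Big(\sqrt\Lambda+\frac s\eta+\frac{\eta\Lambda}{s}\Big)\;.
\end{equation}
Letting $s\to0$ excludes $\Lambda=0$. The choice $s=\eta\sqrt\Lambda$ then gives $|\kappa|\leq C\eta^{-\eps}M^2\sqrt\Lambda$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In this section $s=0$. We construct a rule whose leak is controlled by $\cM_p$, and then apply Proposition \ref{prp:leak}.

\subsection{Counting the states in the window}

For a finite set $Q\subset\Z^3$, let $S(Q):=\sum_{x\in Q}n(x)=\Tr(1_Q\varrho1_Q)$.

\begin{lemma}\label{lem:count}
There is $C>0$ such that, for all finite $Q$ and all integers $j\geq0$,
\begin{equation}
\mathbb P\big(S(Q)\geq4j\big)\leq(C\eta|Q|)^j\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $\check\theta_a\in\ell^1(\Z^3)$ be the convolution kernel of $\theta_a$. The Cauchy--Schwarz inequality for the positive form $\im G$ gives
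\[
n(x)\leq\eta\sum_a\|\check\theta_a\|_{\ell^1}\sum_y|\check\theta_a(y-x)|\,\tr\im G(y,y)\;.
\]
Hence $S:=S(Q)$ is at most $\eta\sum_yw_y\tr\im G(y,y)$, with deterministic weights $w_y\geq0$ such that $\sum_yw_y\leq C|Q|$.

Let $S^{(y)}$ be the value of $S$ after $V_y$ is replaced by an independent copy. This replacement changes $G$ by an operator of rank at most $2$. It therefore changes $\varrho$ by an operator of rank at most $4$ and norm at most $1$, so that $|S-S^{(y)}|\leq4$. The variable $S^{(y)}$ is independent of $V_y$ and has the law of $S$. By Lemma \ref{lem:avg}, for $j\geq1$,
\begin{align*}
\mathbb P(S\geq4j)\leq\E\big[S\,1_{\{S\geq4j\}}\big]&\leq\eta\sum_yw_y\,\E\big[\tr\im G(y,y)\,1_{\{S^{(y)}\geq4j-4\}}\big]\\
&\leq C\eta|Q|\;\mathbb P(S\geq4j-4)\;.
\end{align*}
Induction on $j$ concludes the proof.
\end{proof}

\subsection{From the Green's function to the window unitary}

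For a covariant operator $A$ and $p>0$, define
\begin{equation}
\Theta(A;L):=\Big(\sum_{|x|>L}\E|A(x,0)|^2\Big)^{1/2}\;,\qquad[A]_p:=\sup_{L>0}L^{p/2}\,\Theta(A;L)\;.
\end{equation}
The quantity $[\,\cdot\,]_p$ is a seminorm. It is invariant under adjoints and vanishes on the identity.

\begin{lemma}\label{lem:calc}
For every $p>0$ there are $m$ and $C$ such that, for every covariant unitary $Y$ and every smooth function $g$ on the unit circle,
\begin{equation}
[g(Y)]_p\leq C\,\|g\|_{C^m}\,[Y]_p\;.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty(\R^3;[0,1])$ with $\varphi=1$ for $|x|\leq1$ and $\varphi=0$ for $|x|\geq2$. Let $A_L$ be the operator with kernel $\varphi((x-y)/L)A(x,y)$. It is an integral of the conjugates $e^{ik\cdot X}Ae^{-ik\cdot X}$ against a measure whose total variation does not depend on $L$. Thus $\|A_L\|\leq C\|A\|$. Moreover, $\|A-A_L\|_2\leq\Theta(A;L)$.

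Let $A,B$ be covariant unitaries. The product $A_LB_L$ has range at most $4L$, and so
\[
\Theta(AB;4L)\leq\|(A-A_L)B+A_L(B-B_L)\|_2\leq\Theta(A;L)+C\,\Theta(B;L)\;.
\]
Hence $[AB]_p\leq C_p([A]_p+[B]_p)$, with $C_p\geq1$. By induction, $[Y^n]_p\leq(2C_p)^j[Y]_p$ for $|n|\leq2^j$. This bound grows polynomially in $|n|$, and the claim follows by summing the Fourier series of $g$.
\end{proof}

Put $\gamma(x)=(\E|G(x,0)|^2)^{1/2}$. By Minkowski's inequality, the corresponding function for $\theta_aG\theta_b$ is at most the convolution $|\check\theta_a|*\gamma*|\check\theta_b|$. The kernels $\check\theta_a$ decrease rapidly. Young's inequality, with the submultiplicative weight $(1+|x|)^{p/2}$, therefore gives
\[
[Z]_p^2\leq4\eta^2\sum_x|x|^p\,\E|\bG(x,0)|^2\leq C\eta\,\cM_p(E,\eta)\;.
\]
By Lemma \ref{lem:calc},
\begin{equation}\label{eq:Up}
[U]_p^2\leq C\eta\,\cM_p(E,\eta)\;.
\end{equation}

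\subsection{Construction of the cells}

Fix $0<\beta<1/3$ and an integer $j$ with $(1-3\beta)j\geq4$. Set
\[
L=\lceil\eta^{-\beta}\rceil\;,\qquad m=32j\;,\qquad M=10mL\;,
\]
and write $Q(x,r)=\{y:|y-x|\leq r\}$. Call a site $x$ \emph{occupied} if $S(Q(x,2L))>1/8$. As cells we take the nearest-neighbor connected components of the occupied set that have diameter at most $M$. Every remaining site is a cell by itself. This is an $M$-rule.

Let $\mathcal B$ be the event that the origin lies in an occupied component of diameter larger than $M$. On $\mathcal B$ there are occupied sites $x_1,\ldots,x_m$ with $|x_i|=5iL$. The cubes $Q(x_i,2L)$ are disjoint and contained in $Q(0,M)$, so that $S(Q(0,M))>m/8=4j$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:bad}
\mathbb P(\mathcal B)\leq\big(C\eta(2M+1)^3\big)^j\leq C\eta^4\;.
\end{equation}

We next prove the pointwise bound
\begin{equation}\label{eq:near}
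\sum_{y\notin\cC_0(0),\ |y|\leq L}|U(y,0)|^2\ \leq\ 2N\,1_{\mathcal B}+8\sum_{|y|>L}|U(y,0)|^2\;.
\end{equation}
Let $Q=Q(0,L)$. Suppose first that every site of $Q$ is occupied. Then either $Q\subset\cC_0(0)$ or $\mathcal B$ occurs, and (\ref{eq:near}) holds in both cases.

Otherwise $Q\subset Q(x,2L)$ for some unoccupied site $x$. Then $\|\varrho^{1/2}1_Q\|^2\leq S(Q)\leq1/8$. Let $\psi=(U-1)e$, where $e$ is one of the $2N$ basis vectors at the origin. By (\ref{eq:window}),
\[
\tfrac1{\sqrt2}\|\psi\|\leq\|\varrho^{1/2}\psi\|\leq\tfrac1{\sqrt8}\|\psi\|+\|1_{Q^c}\psi\|\;.
\]
Thus $\|\psi\|^2\leq8\|1_{Q^c}\psi\|^2$. Summing over $e$ proves (\ref{eq:near}).

\subsection{Conclusion}

Combine (\ref{eq:bad}) and (\ref{eq:near}), and decompose the region $|y|>L$ into dyadic shells. Since $p>2$,
\[
\eta\Lambda\leq C\eta^4+C\sum_{|y|>L}\frac{|y|^2}{L^2}\,\E|U(y,0)|^2\leq C\eta^4+C\,[U]_p^2\,L^{-p}\;.
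\]
Together with (\ref{eq:Up}) and Proposition \ref{prp:leak}, this yields
\begin{equation}
c\,\eta^\eps L^{-4}\leq\Lambda\leq C\eta^3+C\,\cM_p(E,\eta)\,L^{-p}\;.
\end{equation}
Since $L^{-4}\geq c\,\eta^{4/3}$, the term $C\eta^3$ can be absorbed in the left-hand side for small $\eta$. We obtain
\[
\cM_p(E,\eta)\geq c\,\eta^{\eps-\beta(p-4)}\;,
\]
uniformly in $E\in I$. Taking $\beta$ close to $1/3$ proves Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
Since $|G(x,0)|\leq\sqrt2/\eta$, we have
\[
\sum_x(1+|x|)^7\,\E|G(x,0)|^\vartheta\geq\tfrac12\,\eta^{1-\vartheta}\cM_7(E,\eta)\geq c\,\eta^{-\vartheta+\eps}\;.
\]
This proves (i).

For (ii), let $I$ be a compact interval of positive length in the interior of $\{f=1\}$, and let $\eta=1/T$. By Plancherel's theorem, the left-hand side of (\ref{eq:dyn}) equals
\begin{equation}\label{eq:planch}
\frac\eta\pi\int_\R dE\,\sum_x(1+|x|)^p\,\E\,\big|\big(G(E+i\eta)f(H)\big)(x,0)\big|^2\;.
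\end{equation}
For $E\in I$, write $(1-f(t))/(t-z)=g_z\big((t+i)/(t-i)\big)$. The function $g_z$ is smooth on the unit circle, with $g_z(1)=0$. Its derivatives are bounded uniformly in $E\in I$ and $0<\eta\leq1$. Thus
\[
G(z)-G(z)f(H)=g_z(Y)\;,\qquad Y=1+2iG(i)\;.
\]
Smoothness in $k$ (Lemma \ref{lem:apriori}(a)) gives $[Y]_{p+1}<\infty$. By Lemma \ref{lem:calc}, $\sum_x(1+|x|)^p\,\E|g_z(Y)(x,0)|^2\leq C$. Hence (\ref{eq:planch}) is at least
\[
\frac1{2\pi}\int_IdE\,\cM_p(E,\eta)-C\eta\;,
\]
and Theorem \ref{thm:main} applies.
\end{proof}

\appendix

\section{Proof of technical lemmas}\label{app:tech}

\subsection{Proof of Lemma \ref{lem:esa}}

Almost surely $|V_x|\leq C(1+|x|)^{1/4}$, with a random constant. We fix such a realization. The space $R\cS$ is contained in $\cS$ and is dense in $\Ran\Pi$, and $H$ is symmetric on it. The identity $R-R^*=2iRR^*=2iR^*R$ shows that $R\cS=R^*\cS$.

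Suppose that $H^*\psi=i\psi$ with $\psi\in\Ran\Pi$. Testing against $R^*f$, $f\in\cS$, gives $\psi=-\lambda RV\psi$. Let $\varphi_n(x)=\varphi(x/n)$, with $\varphi$ as in the proof of Lemma \ref{lem:calc}, and set $\psi_n=-\lambda R\varphi_nV\psi\in R\cS$. Then
\[
\psi_n-\varphi_n\psi=-\lambda[R,\varphi_n]V\psi\;,\qquad(H-i)\psi_n=\lambda\Pi V(\psi_n-\varphi_n\psi)\;.
\]
The kernel of $[R,\varphi_n]$ is bounded by $Cn^{-1}(1+|x-y|)^{-5}$, and it vanishes unless $\min(|x|,|y|)\leq2n$. By the Schur test, the operators $[R,\varphi_n]V$ and $V[R,\varphi_n]V$ have norm $O(n^{-1/2})$. Hence $\psi_n\to\psi$, while $\|\psi_n\|\leq\|(H-i)\psi_n\|\to0$. So $\psi=0$. The same argument applies with $-i$ in place of $i$.\qed

\medskip
Finitely supported sequences are dense in $\cS$. Therefore the countably many vectors $R\delta_{x,\sigma}$, where $\delta_{x,\sigma}$ is the standard basis, already span a core for $H$.

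\subsection{Proof of Lemma \ref{lem:avg}}

Let $g(v)$ be the $2\times2$ matrix $G(y,y)$ when $V_y=v$ and the other variables are fixed. The two vectors $\Pi_s\delta_{y,\sigma}$ are linearly independent, so $\im g(v)>0$. The resolvent identity gives
\[
g(v)=\big(g(0)^{-1}+\lambda v\big)^{-1}\;.
\]
Both eigenvalues of $g(0)^{-1}$ lie in the open lower half-plane. It follows that $\int dv\,\tr\im g(v)=2\pi/\lambda$. The Gaussian density is at most $(2\pi)^{-1/2}$, and the claim follows.\qed

\subsection{Proof of Lemma \ref{lem:apriori}}

Let $\widetilde V=\lambda V+i-z$. For $f\in\cS$ we have $(H-z)Rf=\Pi f+\Pi\widetilde VRf$. This identity, and its analogue with $\bar z$ and $R^*$, give
\begin{equation}\label{eq:res}
G=(1-G\widetilde V)R=R(1-\widetilde VG)
\end{equation}
in the algebra $\bigcap_{r<\infty}L^r$. The same equations hold for $e^{ik\cdot X}G_{s,\lambda}e^{-ik\cdot X}$, with $R$ replaced by $e^{ik\cdot X}R_se^{-ik\cdot X}$. The latter operator is smooth in $(k,s)$ in operator norm. If primes refer to a second value of $(k,s,\lambda)$, then (\ref{eq:res}) implies
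\begin{equation}
G-G'=(1-G\widetilde V)(R-R')(1-\widetilde V'G')-G(\widetilde V-\widetilde V')G'\;.
\end{equation}
Since $\|G\|\leq1/\eta$, H\"older's inequality shows that $G$ is locally Lipschitz in every $L^r$. It then shows that $G$ is differentiable, with
\begin{equation}\label{eq:der}
\partial G=(1-G\widetilde V)(\partial R)(1-\widetilde VG)\quad\text{for }\partial=\partial_j,\partial_s\;,\qquad\partial_\lambda G=-GVG\;.
\end{equation}
Iterating (\ref{eq:der}) proves that $G$, and hence $Z$, is smooth.

A derivative of order $|\alpha|$ of $Z^n$ is a sum of at most $|n|^{|\alpha|}$ products. In each product, at most $|\alpha|$ factors are derivatives of $Z$ or $Z^*$, and the others are unitary. The Fourier coefficients of $u$ decrease rapidly, so $U=\sum_n\hat u_nZ^n$ is smooth as well. This proves (a).

For (b), Lemma \ref{lem:avg} gives $\|G\|_2^2=\eta^{-1}\E\tr\im G(0,0)\leq C/\eta$. Interpolating with $\|G\|\leq1/\eta$, we get
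\[
\|G\|_r\leq C\eta^{1/r-1}\qquad\text{for }r\geq2\;.
\]
Since $|u(w)-1|\leq C|w-1|$, the first bound in (\ref{eq:apriori}) follows.

By (\ref{eq:der}), $\partial^\alpha G$ is a finite sum of products of $G$, $\widetilde V$ and derivatives of $R$. Each product has at most $|\alpha|+1$ factors $G$. Estimate one of these factors, if there is one, in $L^{r''}$ with $r''>r$ close to $r$. Estimate the other factors $G$ in operator norm, and the factors $\widetilde V$ in $L^{r'''}$ with $r'''$ large. This gives
\[
\|\partial^\alpha Z\|_r\leq C\eta^{1/r-|\alpha|-\eps}\;.
\]
Finally, in each product that makes up $\partial^\alpha Z^n$, estimate a factor differentiated $l$ times in $L^{r|\alpha|/l}$. We obtain $\|\partial^\alpha Z^n\|_r\leq C|n|^{|\alpha|}\eta^{1/r-|\alpha|-\eps}$. Summing against $\hat u_n$ proves (b).\qed

\section{Symmetries}\label{app:sym}

Here we prove Lemma \ref{lem:sym}. The idea is that scattering processes with different values of $q_a-q_b$ involve disjoint sets of Fourier modes of the white noise $V$, and these modes are independent.

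The map
\[
\mathcal W_s:\ \bigoplus_a\Ran\Pi_a\to\Ran\Pi_s\;,\qquad(\psi_a)_a\mapsto\sum_ae^{isq_aX_3}\psi_a\;,
\]
is unitary, and it sends $\bigoplus_aR\Pi_a\cS$ onto the core $R_s\cS$. The operator $e^{-is\Gamma X_3}\bG_{s,\lambda}e^{is\Gamma X_3}$ is the resolvent of $\widehat H_{s,\lambda}:=\mathcal W_s^*H_{s,\lambda}\mathcal W_s$, extended by zero.

The kinetic part of $\widehat H_{s,\lambda}$ does not depend on $s$. For $f\in R\Pi_a\cS$ and $g\in R\Pi_b\cS$, the matrix element of its potential part is $\lambda$ times
\begin{equation}
\zeta_s(f,g)=\sum_xV_x\,e^{is(q_b-q_a)x_3}\,\Phi(x)\;,\qquad\Phi(x)=\langle f(x),g(x)\rangle_{\C^2}\;.
\end{equation}
The function $\Phi$ decreases rapidly, and its Fourier transform is supported in $\overline{B_b}-\overline{B_a}$. The variables $\zeta_s(f,g)$ are centered and jointly Gaussian, and $\overline{\zeta_s(f,g)}=\zeta_s(g,f)$. Their joint law is therefore determined by the covariances
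\begin{equation}\label{eq:covar}
\E\,\zeta_s(f,g)\,\overline{\zeta_s(f',g')}=\sum_xe^{is\delta x_3}\,\Phi(x)\,\overline{\Phi'(x)}\;.
\end{equation}
Here $f'$ and $g'$ belong to the valleys $c$ and $d$, and $\delta=(q_b-q_a)-(q_d-q_c)$.

If $\delta=0$, then (\ref{eq:covar}) does not depend on $s$. If $\delta\neq0$, the compact sets $\overline{B_b}-\overline{B_a}$ and $\overline{B_d}-\overline{B_c}$ are disjoint by (\ref{eq:sep}). They remain disjoint after one of them is translated by $s\delta e_3$, provided $s_0$ is small enough. By Parseval's identity, (\ref{eq:covar}) then vanishes for all $|s|\leq s_0$. Thus the joint law of all the matrix elements is independent of $s$.

It remains to pass to the resolvents. By the remark after the proof of Lemma \ref{lem:esa}, all the operators $\widehat H_{s,\lambda}$ have a common deterministic core, spanned by the vectors $R\Pi_a\delta_{x,\sigma}$. Orthonormalize these vectors. The resolvent applied to a vector $\psi$ is the limit, as $n\to\infty$, of the minimizer of $\|(\widehat H_{s,\lambda}-z)f-\psi\|$ over the span of the first $n$ basis vectors. Hence, for each $\lambda$, the resolvent is a Borel function of the matrix elements, and this function does not depend on $s$. This proves the lemma.\qed

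\end{document}
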